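# Orbifold leaf spaces of round spheres: curvature one or four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a singular Riemannian foliation of the unit sphere with closed leaves, at least one of them singular. We prove that if the leaf space is a Riemannian orbifold of dimension at least three, or a good Riemannian orbifold of dimension two, then it has constant curvature 1 or 4. In dimensions at least three, this extends the Gorodski–Lytchak classification of orbifold quotients of spheres from group actions to foliations. It also answers their question of why constant curvature 9 cannot occur.

## 1. Introduction

Let $\mathcal F$ be a singular Riemannian foliation of the unit sphere $M=\mathbb S^n$ with closed leaves. Let $\Pi:M\to X=M/\mathcal F$ be the projection and put $k=\dim X$. Which Riemannian orbifolds occur as $X$?

### Previous results

* For the orbits of a compact group, Gorodski and Lytchak [GL, Theorem 1.1] proved that the universal orbifold cover of $X$ is a weighted complex or quaternionic projective space, or has constant curvature 1 or 4. Their proof classifies the representations involved, using Straume [St] for $k=2$. They write: "We are not aware of a geometric reason, why the curvature cannot be constant equal to 9". They also note that their main reduction procedure has no analogue for foliations.
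* Foliations without singular leaves were classified by Lytchak and Wilking [LW, Corollary 1.2], completing work of Gromoll–Grove and Wilking. The nontrivial ones are the orbit foliations of locally free isometric actions of $\mathbb R$ or $S^3$, and the octonionic Hopf fibration.
* Radeschi [Ra] used Clifford systems to construct inhomogeneous foliations with orbifold quotients of curvature 4 in every dimension. For group actions such quotients have dimension at most 5, so the two classification problems really differ. He also proved that a foliation whose quotient is a hemisphere of curvature 4 is a Clifford foliation.
* For a general foliation with singular leaves and $k\ge3$, the best result I know is topological: $X$ is good, that is, covered by a manifold, and its universal cover is diffeomorphic to a sphere [GL, Theorem 1.5].

### New results

We determine the metric in the last case. Write $\mathbb S^k(r)$ for the round sphere of radius $r$.

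**Theorem A.** *Suppose that $\mathcal F$ has a singular leaf and that $X$ is a Riemannian orbifold of dimension $k\geq2$. If $k=2$, suppose that $X$ is good. Then $X$ is isometric to $\mathbb S^k(1/j)/W$, where $j\in\{1,2\}$ and $W$ is a finite reflection group. Moreover,*
$$n-1=j\Big(k-1+\sum_\alpha m_\alpha\Big).$$
*Here $\alpha$ runs through the reflections of $W$, and $m_\alpha$ is the drop in leaf dimension at a generic point of the corresponding wall.*

**Corollary B.** *Let $\mathcal F$ be any singular Riemannian foliation of $\mathbb S^n$ with closed leaves and codimension $k\ge2$.*

1. *If $X$ is a Riemannian orbifold and $k\ge3$, its universal cover is a weighted complex or quaternionic projective space, or has constant curvature 1 or 4.*
2. *If the regular part of $X$ has constant curvature, that curvature is 1 or 4.*
3. *Suppose that $X$ is a Riemannian orbifold with nonempty boundary, and that each nontrivial local group is generated by one reflection. Then $\mathcal F$ is a Clifford foliation or the orbit foliation of $SO(m+1)$ on the unit sphere of $\mathbb R^{m+1}\oplus\mathbb R^k$.*

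Goodness cannot be dropped when $k=2$, since a half-teardrop occurs as an orbit space [GL]. I do not classify the bad two-dimensional quotients, nor all the foliations with $j=2$.

### Method

The starting point is an idea of Alexandrino and Töben [AT]. When a foliation is locally isoparametric, Weyl chambers allow one to carry data from the regular part across the singular strata. The vanishing of a topological invariant of $M$ then constrains a regular leaf. In [AT] the invariant is $\pi_1(M)$, and the conclusions are trivial holonomy and a Coxeter chamber as leaf space.

We use this first in its original form, as extended by Lytchak [Ly], and then in higher degrees. The vanishing of the intermediate cohomology of $M$ forces the Schubert classes of the local isoparametric models to exist globally on a regular leaf (§3). An argument in the spirit of Münzner [Mü] then gives the dimension formula with $j\le2$ (§4). Jacobi fields turn this bound into metric rigidity (§§5–6).

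## 2. The chamber and its leaves

We assume the hypotheses of Theorem A until the end of §6. We use the following known facts.

**(F1)** $X$ is a Riemannian orbifold if and only if all infinitesimal foliations are isoparametric, and if and only if the curvature of its regular part is bounded [LT, Theorem 1.4]. The orbifold geodesics are the projections of horizontal geodesics. If $x$ is a basic normal field along a regular leaf, then $p\mapsto\exp_p(tx)$ is a submersion onto a leaf [LT, §4], [AT2].

**(F2)** Since $M$ is simply connected, $\partial X$ is the set of singular leaves. If $X$ is good, there are no exceptional leaves, and all local groups are reflection groups [Ly, Theorems 1.6 and 1.8].

**(F3)** A compact positively curved orbifold of dimension at least three with nonempty boundary is good, and its universal cover is diffeomorphic to a sphere [GL, Theorem 1.5].

Thus $X=N/W$, where $N$ is diffeomorphic to $S^k$ and $W$ is finite. By O'Neill's formula, $\sec_N\ge1$.

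The stabilizer of a chamber fixes the unique point of that chamber farthest from its boundary, so it is trivial by (F2). Hence $(W,S)$ is a Coxeter system, and $X$ is a chamber with faces $X_s$, $s\in S$ [Da, Chapter 10]. By the soul theorem, the wall $N_\alpha$ of each reflection is a sphere dividing $N$ into two discs.

For $I\subset S$, put $X_I=\bigcap_{s\in I}X_s$, with relative interior $X_I^\circ$. Let $w_I$ be the longest element of $W_I=\langle I\rangle$, and put
$$w_0=w_S,\qquad D(w)=\{s\in S:\ell(ws)<\ell(w)\}.$$

**Lemma 2.1.** *For $I\ne S$, the stratum $X_I^\circ$ is nonempty and contractible. Either $X_S$ is a sphere of dimension $k-|S|\geq 0$, or it is empty and $|S|=k+1$.*

*Proof.* Davis's formula [Da, Chapter 8] reads
$$H_*(N)\cong\bigoplus_{w\in W}H_*\Big(X,\bigcup_{s\in D(w)}X_s\Big).$$
The terms $w=e$ and $w=w_0$ account for all the homology of the sphere $N$. Hence $X$ is acyclic, and so is $\bigcup_{s\in I}X_s$ for $\emptyset\ne I\ne S$. By Mayer–Vietoris, $X_I$ is nonempty and acyclic for $I\ne S$.

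Such a face is therefore a point or has nonempty boundary. It is locally convex in $N$, so the soul construction contracts it. Finally, $X_S$ is the boundary of $X_{S\setminus\{s\}}$, which is a disc or a point by the soul theorem. ∎

From now on, cohomology has coefficients in $\mathbb F_2$ unless stated otherwise. Let $L$ be a regular leaf and $L_I$ a leaf over $X_I^\circ$.

A tube around $L_I$ is a bundle of slices carrying an isoparametric foliation with Weyl group $W_I$; see (F1) and [MR]. Since there are no exceptional leaves, each nearby leaf meets a slice in a single leaf of this foliation [Ly, proof of Theorem 1.8]. The focal maps in the slices give fibre bundles
$$p_I:L\to L_I,\qquad p_{IJ}:L_I\to L_J\quad(I\subset J).$$
Lemma 2.1 canonically identifies the cohomology of all leaves over $X_I^\circ$ for $I\neq S$. Under these identifications, pullback and integration along the fibres do not depend on the tube used.

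The fibre of $p_s$ is a sphere of dimension $m_s\ge1$. The multiplicities agree on conjugate generators, so $m_\alpha$ is defined for every reflection. For a reduced word $w=s_1\cdots s_l$, put $|w|=\sum m_{s_i}$. Set
$$\mu=|w_0|=\sum_\alpha m_\alpha,\qquad a=k-1+\mu\ge2 .$$

The fibre $F_J$ of $p_J$ is an isoparametric submanifold, with Poincaré polynomial $\sum_{w\in W_J}t^{|w|}$. For a reduced word $w_J=s_1\cdots s_l$, the Bott–Samelson manifold
$$\{(x_0,\dots,x_l)\in L^{l+1}:p_{s_i}(x_{i-1})=p_{s_i}(x_i)\}$$
maps to $L\times_{L_J}L$, by taking endpoints, with degree one mod 2. These are results of Hsiang–Palais–Terng [HPT], applied fibrewise.

On $H=H^*(L)$, consider the operators
$$\partial_s=p_s^*\,p_{s!}$$
of degree $-m_s$. They are the analogues of the divided differences of Bernstein–Gelfand–Gelfand and Demazure. They satisfy $\partial_s^2=0$ and are self-adjoint for the Poincaré pairing. The degree-one statement for $|J|=2$ gives the braid relations.

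Thus $\partial_w$ is defined using any reduced word. The product $\partial_v\partial_w$ equals $\partial_{vw}$ if the lengths add, and is zero otherwise. Applying the degree-one statement to a word for $w_J$ that ends in a word for $w_I$ gives
$$p_J^*\,p_{IJ!}=\partial_{w_Jw_I}\,p_I^*. \tag{2.1}$$

All these operators are linear over the subring
$$R=\bigcap_{s\in S}\operatorname{im}p_s^*\subset H.$$

## 3. Carrying classes across the walls

Filter $M$ by the open sets $M^p=\bigcup_{|I|\le p}\Pi^{-1}(X_I^\circ)$. The stratum $\Pi^{-1}(X_I^\circ)$ has codimension $|I|+|w_I|$. The Thom isomorphism gives a spectral sequence
$$E_1^{p,q}=\bigoplus_{|I|=p}H^{q-|w_I|}\big(\Pi^{-1}(X_I^\circ)\big)\ \Longrightarrow\ H^{p+q}(M). \tag{3.1}$$
For $I\ne S$, the summand is $H^{q-|w_I|}(L_I)$. If $J=I\cup\{s\}$, the $I$-stratum is attached to the $J$-stratum by the mapping cylinder of $p_{IJ}$. The corresponding component of $d_1$ is therefore $p_{IJ!}$.

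**Proposition 3.1.** *There are classes $\xi_w\in H^{|w|}$, $w\in W$, such that $\xi_e=1$ and*
$$\partial_s\xi_w=\begin{cases}\xi_{ws},&s\in D(w),\\0,&s\notin D(w).\end{cases}\tag{3.2}$$
*They form a basis of $H$ over $R$.*

*Proof.* Suppose that $\xi_w$ has been constructed for all $|w|<q$. We first draw three consequences. By (3.2), whenever $\ell(v)\ge\ell(w)$,
$$\partial_{v^{-1}}\xi_w=\begin{cases}1,&v=w,\\0,&v\ne w.\end{cases}\tag{3.3}$$

*(i) In degrees below $q$, the map $p_I^*$ is injective, with image $\bigcap_{s\in I}\ker\partial_s$.*

For $s\in I$, the operator $\partial_s$ commutes with restriction to $F_I$. By (3.3), the classes $\xi_v$ with $v\in W_I$ and $|v|<q$ have independent restrictions to $F_I$. The Poincaré polynomial shows that these restrictions form a basis of $H^{<q}(F_I)$.

By Leray–Hirsch in this range, every class of degree below $q$ is uniquely of the form $\sum_{v\in W_I}p_I^*(b_v)\xi_v$. By (3.3), it is killed by all $\partial_s$, $s\in I$, exactly when $b_v=0$ for $v\ne e$.

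*(ii) In degrees below $q$,*
$$H=\bigoplus_wR\,\xi_w,\qquad \operatorname{im}p_I^*=\bigoplus_{w:\,I\subset D(w)}R\,\xi_{ww_I}.$$

Independence follows from (3.3). Given $h\ne0$, choose $w$ of maximal length with $r=\partial_{w^{-1}}h\ne0$. Every $\partial_s$ kills $r$, so $r\in R$ by (i). Replacing $h$ by $h-r\xi_w$ and repeating proves the first formula. The second follows from (i) and (3.2), since the elements $ww_I$ with $I\subset D(w)$ are exactly those with no descent in $I$.

*(iii) If $q\le\mu$, then $E_2^{p,q'}=0$ for $p>0$ and $q'<q$.*

For $I\subset D(w)$, let $[w,I]\in H^*(L_I)$ be the class pulling back to $\xi_{ww_I}$. It lies in row $|w|$ of (3.1). By (2.1) and (3.2),
$$d_1[w,I]=\sum_{s\in D(w)\setminus I}[w,I\cup\{s\}]. \tag{3.4}$$
For fixed $w\ne e$, this is the augmented cochain complex of the simplex on $D(w)$, which is exact. Row $q'$ is the direct sum of these complexes tensored with $R^{q'-|w|}$, together with $R^{q'}$ in column zero. The stratum $X_S$ does not contribute because $q'<\mu$. This proves (iii).

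Now let $|w|=q$, where $0<q\le\mu$. The classes $[w,I]$ are already defined for nonempty $I$. Put
$$b=\sum_{s\in D(w)}[w,\{s\}]\in E_1^{1,q}.$$
Formula (3.4) gives $d_1b=0$. If the stratum $X_S$ enters this computation, it does so only through $H^0$, and the computation applies on each component.

All higher differentials of $b$ land in groups that vanish by (iii). Thus $b$ defines an element of $E_\infty^{1,q}$, which is a subquotient of $H^{q+1}(M)$.

For $s\in D(w)$, the class $[w,\{s\}]$ is nonzero. Hence $q-m_s\le\dim L_s$, that is, $q\le n-k$. It follows that $H^{q+1}(M)=0$. Only $d_1$ can hit column one, so $b=d_1\xi_w$ for some $\xi_w\in H^q$. This class satisfies (3.2).

The induction is complete, and (i), (ii) and (3.4) now hold in all degrees. ∎

Put $\delta=\xi_{w_0}$, so that $\partial_{w_0}\delta=1$ and $\partial_{w_0}H=R$. Each $p_{I!}$ is surjective, since $p_I^*p_{I!}(r\xi_w)=r\xi_{ww_I}$ for $I\subset D(w)$.

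Let $U=M\setminus L$, and let $\rho:H^*(U)\to H$ be restriction to any other regular leaf.

**Lemma 3.2.** *The image of $\rho$ is $R$.*

*Proof.* The inclusion of another regular leaf can be homotoped within $U$ to $p_s$, by moving the leaf to the face $X_s$. Hence $\operatorname{im}\rho\subset R$.

Conversely, let $r\in R$. We first extend $r$ to the complement of finitely many singular leaves $L_v$.

* If $X_S\ne\emptyset$, remove the leaf over one point $v\in X_S$. All strata of $X\setminus\{v\}$ are contractible. By (3.4), the spectral sequence of $M\setminus L_v$ has $E_2=R$, concentrated in column zero. So $r$ extends to $M\setminus L_v$.
* If $X_S=\emptyset$, only the term $[w_0,S]$ is missing from the complexes (3.4). It would lie in column $k+1$. Hence $E_2^{p,*}=0$ for $0<p<k$, and $r$ extends to $M^{k-1}$. This is the complement of the leaves $L_v$ over the vertices of $X$.

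In both cases, the obstruction to extending across $L_v$ is, by the Thom isomorphism, a class $b_v\in H^*(L_v)$. Choose $h_v\in H$ whose integral along the fibres of $L\to L_v$ is $b_v$.

Join $\Pi(L)$ to $v$ by an arc through the interior of $X$, radial near $v$. The preimage of the open arc is a closed submanifold $L\times(0,1)$ of $U\setminus\bigcup L_v$. The Gysin image of $h_v$ from this submanifold has obstruction $b_v$ at $L_v$, and none at the other removed singular leaves. It restricts to zero on regular leaves away from the arc. Subtracting these Gysin images from our extension gives a class that extends to $U$ and restricts to $r$. ∎

## 4. The dimension of the sphere

**Theorem 4.1.** *Either $n-1=a$ or $n-1=2a$.*

*Proof.* **Step 1: the additive structure of $R$.** The map $\Pi$ identifies the boundary of a tube around $L$ with $L\times S^{k-1}$. Let $\sigma$ generate $H^{k-1}(S^{k-1})$. Write the restriction of $u\in H^*(U)$ to this boundary as
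$$\rho(u)+\Delta(u)\sigma .$$
Since $\sigma^2=0$,
$$\Delta(uu')=\rho(u)\Delta(u')+\Delta(u)\rho(u'). \tag{4.1}$$
The exact sequence of $(M,U)$ shows that $\Delta:H^i(U)\to H^{i-k+1}$ is bijective for $0<i<n-1$. By Alexander duality, $H^{n-1}(U)=0$ with any coefficients.

In degrees below $\dim L$, define $\Lambda=\rho\Delta^{-1}$. For classes of complementary degrees, $\langle\Lambda(h)h',[L]\rangle$ is the mod 2 linking number of the cycle dual to $h$ with a push-off of the cycle dual to $h'$. Push-offs in opposite directions are homotopic in $U$, because $k\ge2$. So $\Lambda$ is self-adjoint.

The image of $\Lambda$ lies in $R=\operatorname{im}\partial_{w_0}$, and $\partial_{w_0}$ is also self-adjoint. Hence $\Lambda$ vanishes on $\ker\partial_{w_0}$, and $\Lambda(h)=\Lambda(\delta\,\partial_{w_0}h)$. Lemma 3.2 now gives
$$R^i=\Lambda(\delta R^{i-a})\qquad(0<i<n-1).$$

By Proposition 3.1, the top nonzero degree of $R$ is $\dim L-\mu=n-1-a$. Consequently $n-1=ja$ for an integer $j\geq1$, and $R$ has the basis
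$$r_0=1,\qquad r_i=\Lambda(\delta r_{i-1})\in R^{ia}\quad(0<i<j).$$
The product $\delta r_{j-1}$ is the top class of $L$.

**Step 2: $j$ is a power of two.** For $0<i<j$, put $u_i=\Delta^{-1}(\delta r_{i-1})$, so that $\rho(u_i)=r_i$. Induction on $i+l$, using (4.1) and Pascal's rule, gives
$$\Delta(u_iu_l)=\binom{i+l}{i}\delta r_{i+l-1}\quad(i+l\le j),\qquad r_ir_l=\binom{i+l}{i}r_{i+l}\quad(i+l<j). \tag{4.2}$$
If $i+l=j$, then $u_iu_l\in H^{n-1}(U)=0$. Thus $\binom ji$ is even for $0<i<j$, and $j$ is a power of two.

**Step 3: $j$ is not divisible by four.** We use the Pontryagin square
$$\mathfrak P:H^d(\,\cdot\,;\mathbb F_2)\to H^{2d}(\,\cdot\,;\mathbb Z/4),\qquad d\text{ even};$$
compare Massey's application to normal bundles [Ma]. Let $\epsilon$ be induced by the inclusion $\mathbb Z/2\to\mathbb Z/4$, and let $\Sigma$ denote suspension. The standard identities are
$$\mathfrak P(x+y)=\mathfrak P(x)+\mathfrak P(y)+\epsilon(xy),\qquad \mathfrak P(\Sigma x)=\Sigma\,\epsilon(x\,\mathrm{Sq}^1x).$$
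The second says that the suspension of the Pontryagin square is the Postnikov square; see [Th].

Suppose $j\ge4$. Then $u=u_{j/2}$ has even degree $(n-1)/2$, and $\mathfrak P(u)\in H^{n-1}(U;\mathbb Z/4)=0$. Put $r=r_{j/2-1}$ and $h=\delta r$. Restriction to $L\times S^{k-1}$ gives
$$0=\mathfrak P(r_{j/2})+\mathfrak P(h\sigma)+\epsilon(r_{j/2}h\sigma). \tag{4.3}$$
The first term vanishes because $\dim L<n-1$.

The class $h\sigma$ is pulled back from the class $\Sigma^{k-1}h$ on $\Sigma^{k-1}L_+$. If $k\ge3$, the second term vanishes because cup products vanish on a suspension. If $k=2$, it suffices to show that $h\,\mathrm{Sq}^1h=0$. By (4.2), $r^2=0$. Also $\mathrm{Sq}^1r=0$, since $R$ is closed under $\mathrm{Sq}^1$ and lives in degrees divisible by $a\ge2$. Therefore
$$h\,\mathrm{Sq}^1h=\delta(\mathrm{Sq}^1\delta)\,r^2+\delta^2r\,\mathrm{Sq}^1r=0 .$$

Finally, $\binom{j-1}{j/2}$ is odd, so $r_{j/2}h\sigma=\delta r_{j-1}\sigma$. This is the top class of the connected orientable hypersurface $L\times S^{k-1}$, and its image under $\epsilon$ is nonzero. This contradicts (4.3). ∎

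## 5. Counting conjugate points and walls

Let $\gamma$ be a unit speed geodesic of $N$. In a parallel frame of $\gamma'^\perp$, let $\mathcal S$ and $\mathcal C$ be the Jacobi tensors with
$$\mathcal S(0)=\mathcal C'(0)=0,\qquad \mathcal S'(0)=\mathcal C(0)=1.$$
Put $\mathcal M=\mathcal S^{-1}\mathcal C$ and $\lambda=\cot t$. Such quotients of Jacobi tensors are familiar from Lempert–Szőke [LS].

At a conjugate time $t_0$, the matrix $\mathcal M$ has a simple pole whose residue has rank equal to the multiplicity. Indeed, the residue of $\mathcal S^{-1}$ has kernel $\operatorname{im}\mathcal S(t_0)$, while $\operatorname{im}\mathcal S(t_0)+\operatorname{im}\mathcal C(t_0)$ is the whole space.

**Lemma 5.1.**

1. *Along every geodesic,*
$$\mathcal M=\lambda-\sum_i\frac{P_i}{\lambda-\kappa_i},\tag{5.1}$$
*with distinct real $\kappa_i$ and positive semidefinite $P_i$. The Jacobi operator at $t=0$ is $1+3\sum P_i$.*
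2. *There is an isometry $\iota$ of $N$ with $\iota^2=1$ such that $\gamma(t+\pi)=\iota\gamma(t)$ for all geodesics.*
3. *The number $c$ of conjugate points in $(0,\pi]$, counted with multiplicity, is independent of $\gamma$. The number $n_\alpha$ of crossings of $N_\alpha$ in $(0,\pi]$ is the same for all $\gamma\not\subset N_\alpha$. They satisfy*
$$c=k-1+\sum_i\operatorname{rk}P_i,\qquad n-1=c+\sum_\alpha m_\alpha n_\alpha. \tag{5.2}$$

The last formula is an instance of the index decomposition for the transversal Jacobi equation [Wi], [LT]. We include a direct proof.

*Proof.* Suppose first that $\gamma(0)$ lies on no wall. Choose a horizontal lift with initial vector $x$ at a point $p\in L$. Let $E$ be the space of horizontal vectors at $p$ orthogonal to $x$. Let $B$ be the shape operator of $L$ in direction $x$, and let $A=A_x:E\to T_pL$ be O'Neill's tensor.

Given $u\in T_pL$ and $e,e'\in E$, O'Neill's formulas provide a variation through horizontal great circles with variation field
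$$J(t)=(u+e)\cos t+(e'-Bu-Ae-A^*u)\sin t .$$
It projects to the Jacobi field $\mathcal Ce+\mathcal Se'$. For generic $t$, we have $J(t)=0$ when $u=(\lambda-B)^{-1}Ae$ and $e'=A^*u-\lambda e$. Hence
$$\mathcal M=\lambda-A^*(\lambda-B)^{-1}A .$$
Decomposing $T_pL$ into the eigenspaces $V_i=\ker(B-\kappa_i)$ gives (5.1). The Jacobi operator is $1+3A^*A=1+3\sum P_i$.

The pole at $t=\pi$ has full rank, so $\mathcal S(\pi)=0$. By continuity this holds for every geodesic. The index form on $[0,\pi]$ thus has constant nullity on the connected manifold $T^1N$, so $c$ is constant.

Formula (5.1) extends to geodesics starting on walls by taking limits. Here the number of poles is bounded by $c$, and the $P_i$ are bounded by the curvature. The poles $\kappa_i$ are bounded because the conjugate times in $(0,\pi)$ stay away from $0$ and $\pi$. Counting poles gives the first formula in (5.2).

Since $\mathcal S(\pi)=0$ and $k\ge2$, the point $\iota(y)=\exp_y(\pi x)$ does not depend on the unit vector $x$. Thus $\gamma(t\pm\pi)=\iota\gamma(t)$, which proves (2).

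The map $\iota$ preserves each wall, since walls are totally geodesic and have positive dimension. The crossing times of a geodesic not contained in $N_\alpha$ are therefore $\pi$-periodic, and all crossings are transversal. So $n_\alpha$ is locally constant on $T^1N\setminus T^1N_\alpha$. This set is connected, being the complement of a submanifold of codimension two.

Finally, return to the regular point $p$. The fields $J$ with $e=e'=0$ give the differential of the submersion in (F1). At the time $t\in(0,\pi)$ with $\cot t=\kappa_i$, its kernel is $V_i\cap\ker A^*$. At all other times in $(0,\pi]$ it is injective. The dimension of the kernel is the drop in leaf dimension, so
$$\dim V_i-\operatorname{rk}P_i=\sum_{\alpha:\ \gamma(t)\in N_\alpha}m_\alpha .$$
Summing over $i$ and using $\sum\dim V_i=n-k$ proves the second formula in (5.2). ∎

Integrate the number of crossings over $T^1N$. Santaló's formula gives
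$$n_\alpha\operatorname{vol}N=2\operatorname{vol}N_\alpha\int_0^{\pi/2}\cos^{k-1}t\,dt. \tag{5.3}$$
In particular, $n_\alpha\geq1$.

**Proposition 5.2.** *Either $N$ has constant curvature 1 and $n-1=a$, or*
$$c=2(k-1),\qquad n_\alpha=2\ \text{ for all }\alpha,\qquad n-1=2a. \tag{5.4}$$

*Proof.* In curvature 1 we have $c=k-1$ and $n_\alpha=1$, so $n-1=a$. Suppose the curvature is not identically 1. Then $c>k-1$ by Lemma 5.1.

A geodesic of length at most $\pi$ has index at most $c-(k-1)$, and a longer one has index at least $c$. The loop space of $N$ has homology in every degree divisible by $k-1$. By Morse theory, no multiple of $k-1$ lies strictly between $c-(k-1)$ and $c$. Hence $k-1$ divides $c$, and $c\ge2(k-1)$.

Let $d\le\pi/2$ be the maximal distance from $N_\alpha$. The Heintze–Karcher inequality gives
$$\operatorname{vol}N\le2\operatorname{vol}N_\alpha\int_0^d\cos^{k-1}t\,dt.$$
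If $n_\alpha=1$, then (5.3) forces $d=\pi/2$. A farthest point and its mirror image would be at distance $\pi$. By Toponogov's maximal diameter theorem, $N$ would have curvature 1. Thus $n_\alpha\ge2$ for all $\alpha$.

Now (5.2) gives $n-1\ge2a$. By Theorem 4.1, equality holds throughout. ∎

## 6. Rigidity

Assume (5.4). We show that $N$ has constant curvature 4. We begin with a calculation.

**Lemma 6.1.** *Suppose that for the scalar equation $f''+(1+3K(t))f=0$ we have $\mathcal M=\lambda-K_0/(\lambda-\kappa)$, with $K_0>0$. Write*
$$z(t)=\cos t-\kappa\sin t+i\sqrt{K_0}\sin t=|z|e^{i\theta},\qquad\theta(0)=0.$$
*Then*
$$\mathcal S=\sin t\cos\theta,\qquad K=\theta'^2=K_0|z|^{-4}.$$
*In particular, $K$ is constant or has least period $\pi$, and*
$$\int_0^\pi\sqrt K\,dt=\pi,\qquad \frac{K'}{4K}=\kappa+(1+\kappa^2-K_0)\,t+O(t^2). \tag{6.1}$$

*Proof.* The identity $\mathcal M'=-\mathcal S^{-2}$ gives $\mathcal S=\sin t\cos\theta$. We have
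$$\theta'=\frac{\sqrt{K_0}}{|z|^2}=\frac{\sin^2\theta}{\sqrt{K_0}\sin^2t},$$
so $\theta''=2\theta'(\theta'\cot\theta-\cot t)$. Substitution yields $\mathcal S''=-(1+3\theta'^2)\mathcal S$. The remaining claims follow from $\theta(\pi)=\pi$ and the formula for $z$. ∎

### The return map of a wall

Fix a reflection $s$, with wall $Y$, unit normal field $\nu$ and induced metric $g$. For $y\in Y$, let $\gamma_y(t)=\exp_y(t\nu)$.

Since $\gamma_y(-t)=s\gamma_y(t)$, the set of crossing times of $Y$ is symmetric about $0$. It has two elements modulo $\pi$, so they are $0$ and $\pi/2$. We may therefore define
$$\tau:Y\to Y,\qquad\tau(y)=\gamma_y(\pi/2).$$

We have $\gamma_y(-\pi/2)=s\gamma_y(\pi/2)=\gamma_y(\pi/2)$, so $\iota$ fixes $\tau(y)$. If $d\iota$ had eigenvalue $-1$ there, the corresponding geodesic would satisfy $\gamma(t+\pi)=\gamma(-t)$. Its velocity would then vanish at $\pi/2$. Hence $\iota$ is the identity.

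It follows that $\gamma_y(\pi-t)=s\gamma_y(t)$. Thus $\gamma_y$ meets $Y$ orthogonally at time $\pi/2$, and $\tau^2=1$. In particular, $\bar g=\tau^*g$ is a Riemannian metric on $Y$.

**Lemma 6.2.** *For every unit vector $v\in TY$,*
$$\sec(v,\nu)=1+3\bar g(v,v).$$
*If $\bar g=g$, then $N$ has constant curvature 4.*

*Proof.* Along $\gamma_y$, the fields $\mathcal Cv$ are the variation fields of the family of normal geodesics. These geodesics meet the totally geodesic hypersurface $Y$ orthogonally at time $\pi/2$. Hence
$$\mathcal C(\pi/2)=d\tau,\qquad\mathcal C'(\pi/2)=0.$$
By dimension, every normal Jacobi field with zero derivative at $\pi/2$ has the form $\mathcal Cv$.

Let $J=\mathcal Se$. The Jacobi field $J(t)+ds\,J(\pi-t)$ has zero derivative at $\pi/2$ and vanishes at $0$. It is therefore zero, and evaluation at $\pi/2$ gives $\mathcal S(\pi/2)=0$.

Since $c=2(k-1)$, there are no other conjugate points in $(0,\pi)$. Thus $\mathcal M=\lambda-P/\lambda$ with $P$ positive definite, and the Jacobi operator of $\nu$ is $1+3P$. The Wronskian identity gives
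$$(\mathcal M^{-1})'=(\mathcal C^T\mathcal C)^{-1}.$$
At $t=\pi/2$ this says that $d\tau^Td\tau=P$, which proves the first claim.

If $\bar g=g$, then $P=1$, so $\mathcal M=2\cot2t$ and $\mathcal C^T\mathcal C=\cos^2 2t$. The normal exponential map pulls the metric back to
$$dt^2+\cos^2(2t)\,g\qquad\text{on }(-\pi/4,\pi/4)\times Y.$$
Its image is dense, since every normal geodesic has a focal point at distance $\pi/4$. Radial planes have curvature 4. If $k\ge3$, planes tangent to the levels have curvature
$$4+\frac{\sec_Y-4}{\cos^22t}.$$
This is bounded as $t\to\pi/4$, so $\sec_Y=4$. The warped product, and hence $N$, has constant curvature 4. ∎

It remains to prove that $\bar g=g$.

Let $b$ be a unit speed geodesic of $Y$, and put $K(t)=\bar g(b',b')$. Along $b$, the Jacobi equation of $N$ splits off the scalar equation
$$f''+(1+3K)f=0$$
in the direction $\nu$. Its solution with $f(0)=0$ and $f'(0)=1$ is the linearization of the signed distance to $Y$ along nearby geodesics. It has simple zeros, and so has exactly $n_\alpha=2$ zeros in $(0,\pi]$. One of them is $\pi$. By (5.1), **Lemma 6.1 applies to this equation**, from any starting time.

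### The case $k=2$

If $K$ is constant along the circle $Y$, then $K=1$ by (6.1), as required. Otherwise $K$ has least period $\pi$. Since $\iota=1$, the circle $Y$ then has length $\pi$, and (5.3) shows that $N$ has area $\pi$.

Because $c=2$, Lemma 6.1 applies along every geodesic of $N$, with $1+3K$ the Gauss curvature. By (6.1) and Cauchy–Schwarz, the mean of the Gauss curvature along each geodesic is at least 4. Equality holds only if $K\equiv1$ on that geodesic.

By Gauss–Bonnet, the mean over $N$ is exactly 4. Invariance of the Liouville measure and continuity force equality along every geodesic. This contradicts the assumption that $K$ is nonconstant along $Y$.

### The case $k\ge3$

Here we use the geometry of the ambient sphere once more.

**Lemma 6.3.** *The metrics $g$ and $\bar g$ have the same unparametrized geodesics.*

*Proof.* By continuity, it suffices to treat short geodesics $b$ for which neither $b(0)$ nor $\tau b(0)$ lies on a second wall. Lift $b$ to a horizontal great circle $\beta$ in the corresponding singular stratum $Z\subset\mathbb S^n$. Let $\mathcal N_t\subset\mathbb R^{n+1}$ be the normal space of $Z$ in $\mathbb S^n$ at $\beta(t)$, and let $\operatorname{pr}_t$ be the orthogonal projection onto it.

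For a unit vector $\eta\in\mathcal N_0$ and small $\varepsilon>0$, consider the great circle with initial velocity $\beta'(0)\cos\varepsilon+\eta\sin\varepsilon$. It is horizontal, and corresponds to the geodesic of $N$ with initial velocity $b'(0)\cos\varepsilon+\nu\sin\varepsilon$.

For small $t>0$, the distance of the former from $Z$ equals the distance of the latter from $Y$. To first order in $\varepsilon$, Lemma 6.1 gives
$$|\operatorname{pr}_t\eta|\sin t=\sin t\cos\theta(t),\qquad\theta(t)=\int_0^t\sqrt K .$$
The same argument applies from any nearby starting time $t_0<t$. Thus
$$|\operatorname{pr}_t\eta|=\cos\big(\theta(t)-\theta(t_0)\big)\qquad\text{for unit }\eta\in\mathcal N_{t_0}. \tag{6.2}$$

Let $\eta(t)\in\mathcal N_t$ be a unit field, parallel for the normal connection of $Z$. Regard it as a curve in $\mathbb S^n$. Since $\eta'\perp\mathcal N_t$, letting $t\to t_0$ in (6.2) gives $|\eta'|=\theta'$.

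So $\eta|_{[0,t]}$ has length $\theta(t)$. By (6.2), its endpoints are at distance at least $\theta(t)$. Hence it is an arc of a great circle.

The point $\eta(t)$ is reached at time $\pi/2$ by the great circle leaving $\beta(t)$ in the direction $\eta(t)$. Therefore $\Pi(\eta(t))$ is the image of $\tau b(t)$ in $X$. This curve has speed $\sqrt K=|\eta'|$, so the arc $\eta$ is horizontal. By (F1), $\tau\circ b$ is a reparametrized geodesic. ∎

By Weyl's description of projectively equivalent connections, there is a one-form $\psi$ on $Y$ with
$$\bar\nabla_uv-\nabla_uv=\psi(u)v+\psi(v)u.$$
Taking the trace shows that $\psi=d\varphi$, where $k\varphi$ is the logarithm of the ratio of the volume densities. Since $\bar\nabla\bar g=0$,
$$(\nabla_u\bar g)(v,w)=2\psi(u)\bar g(v,w)+\psi(v)\bar g(u,w)+\psi(w)\bar g(u,v). \tag{6.3}$$

Along $b$, this gives $\psi(b')=K'/(4K)$. Compare with the expansion (6.1), for all initial vectors $b'(0)$. We obtain
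$$\nabla\psi=g+\psi\otimes\psi-\bar g. \tag{6.4}$$

Put $F=e^{-2\varphi}$. By (6.4), $\nabla^2F=2F(\psi\otimes\psi-g+\bar g)$. Differentiate once more, using (6.3) and (6.4). The terms containing $\bar g$ and those cubic in $\psi$ cancel, leaving
$$(\nabla_u\nabla^2F)(v,w)+2\,dF(u)g(v,w)+dF(v)g(u,w)+dF(w)g(u,v)=0 .$$

The theorem of Gallot and Tanno [Ga], [Ta] states that a complete connected Riemannian manifold of dimension at least two with a nonconstant solution of this equation has constant curvature 1.

If $F$ were nonconstant, a geodesic in $Y$ would thus have $k-2$ conjugate points in $(0,\pi]$ from directions tangent to $Y$, and two from the direction $\nu$. This would give $k=c=2(k-1)$, contrary to $k\ge3$. Hence $F$ is constant, so $\psi=0$, and (6.4) gives $\bar g=g$.

In both cases, Lemma 6.2 shows that $N=\mathbb S^k(1/2)$. Together with Proposition 5.2, this proves Theorem A. ∎

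## 7. Proof of Corollary B

(1) If there is a singular leaf, apply Theorem A. Otherwise, by [LW, Corollary 1.2], $X$ is $\mathbb S^n$, or $\mathbb S^8(1/2)$, or the quotient of $\mathbb S^n$ by an almost free linear action of $S^1$ or $S^3$. The last quotients are, by definition, the weighted projective spaces.

(2) By (F1), $X$ is a Riemannian orbifold. It is compact and has constant curvature, so it is good [MM]. If there is a singular leaf, apply Theorem A. Otherwise (F2) shows that $\Pi$ is a Riemannian submersion. By the classification in [LW], it is the identity or a Hopf fibration. A Hopf base of constant curvature has curvature 4.

(3) The double of $X$ is a manifold, so $X$ is good. By Lemma 2.1, two distinct faces would meet, which the hypothesis excludes. By Theorem A, $X$ is therefore a hemisphere of curvature 1 or 4.

In curvature 4, $\mathcal F$ is a Clifford foliation by Radeschi's theorem quoted in §1. In curvature 1, each boundary leaf is at distance $\pi$ from another leaf, so it is a point. These points form a great sphere $\mathbb S^{k-1}$. The other leaves keep constant distance from all of them, and so by dimension they are the orbits of $SO(m+1)$, where $m=n-k$. ∎
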